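\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scF}{\mathcal{F}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scP}{\mathcal{P}}
\newcommand{\scS}{\mathcal{S}}
\newcommand{\scT}{\mathcal{T}}
\newcommand{\scW}{\mathcal{W}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\HH}{\operatorname{HH}}
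\newcommand{\coh}{\operatorname{coh}}
\newcommand{\module}{\operatorname{mod}}
\newcommand{\perf}{\operatorname{perf}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Fuk}{\mathop{\mathfrak{Fuk}}\nolimits}

\title{Phantoms and exact Lefschetz fibrations\\
with two-dimensional fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the derived Fukaya category of an exact Lefschetz fibration
whose fiber has real dimension two contains no phantom subcategory.
The same holds for the derived category of a rational surface
with a nodal anticanonical divisor.
In particular, there are no phantoms on smooth projective toric surfaces
or on two-dimensional toric Fano stacks,
and every exceptional collection of maximal length on them is full.
\end{abstract}

\section{Introduction}

A phantom is a non-zero admissible subcategory
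of a smooth proper triangulated category
whose Grothendieck group and Hochschild homology vanish.
Kuznetsov conjectured that phantoms do not occur on smooth projective varieties
\cite{Ku1}, and that an exceptional collection is full
as soon as it is as long as a full one \cite{Ku2}.
Both conjectures turned out to be false,
which raises the problem of deciding where phantoms do occur.
The following is known:
\begin{itemize}
\item
There are phantoms on some surfaces of general type
and on products of such surfaces \cite{BBKS,GO}.
\item
A category with a full exceptional collection can contain a phantom \cite{Ef}.
Krah \cite{Kr} found one on the blow-up of $\bP^2$ in ten general points.
\item
There are no phantoms on $\bP^2$, by Pirozhkov \cite{Pi},
or on its blow-ups in very general points of a smooth cubic,
by Borisov and Kemboi \cite{BK}.
\item
Exceptional collections of maximal length are full
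on del Pezzo surfaces \cite{KuO}
and on the Hirzebruch surface $\bF_2$ \cite{IOU}.
\end{itemize}
The non-existence proofs in \cite{Pi,BK}
restrict objects to a smooth anticanonical curve.
Most toric surfaces have no such curve, beginning with $\bF_3$,
and to our knowledge the problem has remained open for toric surfaces.

We work over $\bC$, and all Lefschetz fibrations are assumed to carry
a relative grading, so that their Fukaya categories are $\bZ$-graded.
Our main result is the following:

\begin{theorem} \label{th:main}
Let $p : \scS \to \bC$ be an exact Lefschetz fibration
whose regular fiber is connected and of real dimension two.
Then every non-zero admissible subcategory of $D^b \Fuk p$
has a non-zero Grothendieck group.
\end{theorem}

There is no restriction on the genus of the fiber
or on the vanishing cycles.
Futaki and Ueda \cite{FU1} draw the quiver with relations $\Gamma^\to$
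of a consistent dimer model with an internal perfect matching
as a collection of circles on a 2-manifold.
This gives a fibration $p$ as above with
$D^b \Fuk p \cong D^b \module \bC \Gamma^\to$,
and the derived category of any two-dimensional toric Fano stack
arises in this way.
A morsification of $x^{m+1} + y^{n+1}$ is another such fibration,
and its derived Fukaya category is that of the tensor product
$\bC A_m \otimes \bC A_n$ of path algebras of Dynkin quivers \cite{FU2}.
Theorem \ref{th:main} therefore gives:

\begin{corollary} \label{cor:stacks}
There are no phantoms in the derived categories of
two-dimensional toric Fano stacks,
of the algebras $\bC \Gamma^\to$,
and of the algebras $\bC A_m \otimes \bC A_n$,
or in the derived Fukaya category of any isolated plane curve singularity.
\end{corollary}

Theorem \ref{th:main} also shows that Krah's surface
is not mirror to any such fibration.
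Our proof uses only the functor to the Fukaya category of the fiber.
Its algebro-geometric counterpart is the restriction to an anticanonical cycle,
which leads to the following:

\begin{theorem} \label{th:surface}
Let $Y$ be a smooth projective rational surface
having a reduced anticanonical divisor with at worst nodes.
Then every non-zero admissible subcategory of $D^b \coh Y$
has a non-zero Grothendieck group.
\end{theorem}

This applies to all smooth projective toric surfaces,
to their blow-ups in any number of points of the toric boundary,
and to all weak del Pezzo surfaces.
No genericity is assumed.
Some hypothesis is necessary,
since the anticanonical system of Krah's surface is empty.
We do not treat surfaces all of whose anticanonical divisors
are non-reduced or have worse singularities than nodes.

\begin{corollary} \label{cor:full}
Let $\scT$ be one of the categories in
Theorem \ref{th:main}, Corollary \ref{cor:stacks} or Theorem \ref{th:surface},
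and let $n$ be the rank of $K_0(\scT)$.
Then any exceptional collection of length $n$ in $\scT$ is full,
and any semiorthogonal decomposition of $\scT$
has at most $n$ non-zero components.
\end{corollary}

The idea we take from \cite{FU1} is to regard the category
as the directed category of a collection of circles on a 2-manifold $M$.
This makes the free group $\pi_1(M)$ available.
We show that a phantom would give an endofunctor
of the Fukaya category of $M$ which sends arcs to closed curves
and commutes with tensoring by unipotent local systems.
Such a local system is trivial on every arc,
while no non-contractible closed curve is invisible to all of them.
Hence the endofunctor is zero.

Restricting an admissible subcategory to an anticanonical divisor
and studying the resulting endofunctor
is the strategy of \cite{Pi,BK}, and goes back to Addington \cite{Ad}.
The commutation with local systems is related to
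the invariance of admissible subcategories under $\Pic^0$,
due to Kawatani and Okawa \cite{KaO}.
Here, however, the local systems live on the fiber
and need not extend to the total space.
The induction on nilpotent quotients is modeled
on Stallings' theorem on lower central series \cite{St}.

The paper is arranged in three further sections.
Section \ref{sc:surface} describes the category associated with a 2-manifold
and the action of local systems on it.
Section \ref{sc:admissible} studies admissible subcategories
in the presence of an anticanonical functor.
In Section \ref{sc:geometry} we construct such functors
and deduce the results stated above.

\section{A triangulated category from a 2-manifold} \label{sc:surface}

We begin with the partially wrapped Fukaya category of a 2-manifold,
in the form given in \cite{HKK,LP2}:
\begin{itemize}
\item
Let $M$ be a compact connected oriented 2-manifold with non-empty boundary,
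equipped with a line field and with a finite set of {\em stops} in $\partial M$
meeting every boundary component.
Fix disjoint graded arcs which cut $M$ into disks,
each containing exactly one stop.
\item
The quiver $Q$ has a vertex for each arc,
and an arrow for each segment of $\partial M$
which joins consecutive endpoints of arcs and contains no stop.
The composition of two arrows is declared to be zero
unless they continue each other along $\partial M$.
These monomial relations define a graded gentle algebra $\Lambda$.
\item
We always assume that $Q$ has no oriented cycle.
Stops and arcs with this property exist on every $M$:
present $M$ as a simple branched cover of the disk,
put the stops over one boundary point,
and take a distinguished basis of thimbles as the arcs.
\item
We write $\scW$ for the category of twisted complexes over $\Lambda$,
and $P_v$ for the object corresponding to a vertex $v$.
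A non-zero path from $v$ to $v'$ is a morphism from $P_v$ to $P_{v'}$.
The $P_v$ form a full exceptional collection,
so $\scW$ is proper and idempotent-complete.
\item
Let $w$ be a closed walk of positive length in the underlying graph of $Q$
which is cyclically reduced and not a proper power.
Cutting $w$ at the changes of direction and at the relations,
one obtains a cyclic sequence of non-zero paths $u_1, \dots, u_s$,
where $u_i$ joins vertices $v_{i-1}$ and $v_i$ in one direction or the other.
Suppose that integers $n_i$ are given so that each $u_i$ has degree one
as a morphism between $P_{v_{i-1}}[n_{i-1}]$ and $P_{v_i}[n_i]$.
For an automorphism $t$ of a finite-dimensional vector space $V$,
the {\em band object} $B(w, V, t)$ is the twisted complex
$$
 \bigoplus_{i \in \bZ / s} V \otimes P_{v_i}[n_i]
 \quad \text{with differential} \quad
 \sum_{i=1}^{s-1} \id_V \otimes u_i + t \otimes u_s .
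$$
It represents a closed curve in $M$ with a local system.
Open walks similarly give {\em string objects}, which represent arcs.
\end{itemize}

We use the following classification,
which is due to Bekkert and Merklen \cite{BM} in the ungraded case:

\begin{theorem}[{Haiden--Katzarkov--Kontsevich \cite[Theorem 4.3]{HKK}}]
\label{th:HKK}
Every object of $\scW$ is a finite direct sum of indecomposable objects,
uniquely up to isomorphism and order.
The indecomposable objects are the string objects
and the band objects $B(w, V, t)$ for which $t$ is a single Jordan block.
The dimension of $V$ is determined
by the isomorphism class of such a band object.
\end{theorem}

Let $\scF \subset \scW$ be the full subcategory
of finite direct sums of band objects.
Morphisms between indecomposable objects
are counted by intersection points \cite{OPS}.
The small arcs surrounding the stops are disjoint from every closed curve,
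and every string object has a non-zero morphism to or from a shift of one of them.
Thus $\scF$ consists of the objects
which are orthogonal on both sides to these small arcs,
and it is closed under cones and direct summands.

\begin{definition}
A {\em local system} $E$ consists of
a finite-dimensional vector space $E_v$ for each vertex $v$ of $Q$
and an isomorphism $E_a : E_v \to E_{v'}$ for each arrow $a : v \to v'$.
It is {\em unipotent} if it is an iterated extension
of the trivial local system $\bC$.
The dg functor $\tau_E : \scW \to \scW$ is defined by
$$
 \tau_E(P_v) = E_v \otimes P_v, \qquad \tau_E(u) = E_u \otimes u
$$
for a vertex $v$ and a non-zero path $u$,
and is extended to twisted complexes termwise.
\end{definition}

This is well defined because the relations are monomial.
One has $\tau_\bC = \id$ and
\begin{equation} \label{eq:arc}
 \tau_E(P_v) \cong P_v^{\oplus \rank E}.
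\end{equation}
An exact sequence $0 \to \bC \to E \to E' \to 0$ of local systems
gives an exact sequence of the corresponding $\Lambda$-bimodules,
and hence an exact triangle of functors
\begin{equation} \label{eq:extension}
 \id \to \tau_E \to \tau_{E'} \to \id[1].
\end{equation}
In contrast to \eqref{eq:arc}, closed curves detect unipotent local systems:

\begin{proposition} \label{prop:detect}
Let $Z$ be an object of $\scF$ such that
$\tau_E(Z) \cong Z^{\oplus \rank E}$
for every unipotent local system $E$.
Then $Z = 0$.
\end{proposition}

\begin{proof}
Suppose that $Z \ne 0$,
and choose an indecomposable summand $B(w, V, t)$ of $Z$
for which $n = \dim V$ is maximal.
Trivializing $E$ along $u_1, \dots, u_{s-1}$, one obtains
$$
 \tau_E B(w, V, t) \cong B(w, V \otimes E_{v_0}, t \otimes h),
$$
where $h$ is conjugate to the holonomy of $E$ along $w$ or to its inverse.

Since $w$ is cyclically reduced and of positive length,
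it is a non-trivial element of the free group $\pi_1(Q)$.
Let $x_1, \dots, x_b$ be free generators.
The Magnus expansion $x_i \mapsto 1 + X_i$ embeds $\pi_1(Q)$
in the units of $\bC \langle\!\langle X_1, \dots, X_b \rangle\!\rangle$.
Hence $w$ acts non-trivially on
$$
 E = \bC \langle X_1, \dots, X_b \rangle / (X_1, \dots, X_b)^N
$$
for large $N$, and this representation is a unipotent local system.
Then $h$ has a Jordan block of some size $d \ge 2$,
so that $t \otimes h$ has a Jordan block of size $n + d - 1 > n$.
It follows that $\tau_E(Z)$ has an indecomposable summand
whose local system has rank greater than $n$.
By Theorem \ref{th:HKK} and the choice of $n$,
no direct sum of copies of $Z$ has such a summand.
\end{proof}

\section{The admissible subcategory} \label{sc:admissible}

In this section, categories are pretriangulated dg categories
and functors are quasi-functors.
We use the following standard facts \cite{AL,Ku1,TV}:
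\begin{itemize}
\item
Functors from $\scC$ to $\scD$ form a triangulated category $\Fun(\scC, \scD)$,
and composition is exact in each variable.
\item
A category is {\em saturated} if it is smooth, proper and idempotent-complete.
A functor $\rho$ from a saturated category to a proper one
has a right adjoint $\rho^R$,
whose unit and counit are morphisms in these functor categories.
\item
A saturated category $\scC$ has a Serre functor $S_\scC$, and
\begin{equation} \label{eq:HH}
 \Hom(\id, S_\scC[i]) \cong \HH_i(\scC)^\vee .
\end{equation}
\item
If $j : \scP \to \scC$ is the inclusion of an admissible subcategory
of a saturated category,
then $\scP$ is saturated and $S_\scP \cong j^R S_\scC \, j$.
\item
Both $K_0$ and $\HH_*$ are additive under semiorthogonal decompositions,
compatibly with the Chern character.
If $\scC$ has a full exceptional collection,
then for every admissible $\scP \subset \scC$
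the group $K_0(\scP)$ is therefore free, and
\begin{equation} \label{eq:chern}
 \HH_*(\scP) = \HH_0(\scP) \cong K_0(\scP) \otimes \bC .
\end{equation}
\end{itemize}

\begin{definition}
A functor $\rho : \scC \to \scD$ from a saturated category to a proper one
is {\em anticanonical} if the unit of adjunction fits into an exact triangle
\begin{equation} \label{eq:anticanonical}
 \id \to \rho^R \rho \to S_\scC[-1] \to \id[1]
\end{equation}
in $\Fun(\scC, \scC)$.
\end{definition}

This is a weak form of a relative Calabi--Yau structure
of dimension two \cite{BrD}.
The condition depends only on the bimodule
$(X, X') \mapsto \hom(\rho X, \rho X')$ and the map to it from the diagonal,
so it is preserved by composing $\rho$ with a fully faithful functor.
It is also preserved by restriction to an admissible subcategory
$j : \scP \to \scC$,
as one sees by applying $j^R (-) j$ to \eqref{eq:anticanonical}.

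We call an endofunctor $\tau$ {\em unipotent}
if there are functors $0 = \tau_0, \tau_1, \dots, \tau_r = \tau$
and exact triangles
\begin{equation} \label{eq:unipotent}
 \id \to \tau_i \to \tau_{i-1} \xrightarrow{\delta_i} \id[1],
 \qquad i = 1, \dots, r.
\end{equation}
By \eqref{eq:extension}, the functor $\tau_E$ is unipotent if $E$ is.
The next lemma is the main step of the proof.

\begin{lemma} \label{lm:commute}
Let $\rho : \scP \to \scD$ be an anticanonical functor,
and assume that $\HH_0(\scP) = 0$.
Then
$$
 \tau \rho \rho^R \cong \rho \rho^R \tau
$$
for every unipotent endofunctor $\tau$ of $\scD$.
\end{lemma}

\begin{proof}
Given endofunctors $\Phi$ of $\scP$ and $\sigma$ of $\scD$
and a morphism $\theta : \rho \Phi \to \sigma \rho$,
let $\theta^\sharp : \Phi \rho^R \to \rho^R \sigma$
be the morphism adjoint to the composition
$$
 \rho \Phi \rho^R \xrightarrow{\ \theta \rho^R\ } \sigma \rho \rho^R
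  \longrightarrow \sigma
$$
with the counit.
This operation is natural.
Namely, if $\theta' : \rho \Phi' \to \sigma' \rho$ is another such morphism,
and $f : \Phi \to \Phi'$ and $g : \sigma \to \sigma'$ satisfy
$\theta' \circ \rho f = g \rho \circ \theta$, then
\begin{equation} \label{eq:mate}
 \theta'^\sharp \circ f \rho^R = \rho^R g \circ \theta^\sharp .
\end{equation}
If $\Phi$, $\sigma$ and $\theta$ are identities, then so is $\theta^\sharp$.

Let $\tau_i$ be as in \eqref{eq:unipotent}.
By induction on $i$, we construct
a unipotent endofunctor $\Phi_i$ of $\scP$
and an isomorphism $\theta_i : \rho \Phi_i \to \tau_i \rho$
such that $\theta_i^\sharp$ is also an isomorphism.
We start with $\Phi_0 = 0$.

Suppose that $\Phi_{i-1}$ and $\theta_{i-1}$ are given.
Adjunction and \eqref{eq:anticanonical} give an exact sequence
$$
 \Hom(\Phi_{i-1}, \id[1])
  \xrightarrow{\ \rho\ } \Hom(\rho \Phi_{i-1}, \rho[1])
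  \longrightarrow \Hom(\Phi_{i-1}, S_\scP).
$$
One has $\Hom(\id, S_\scP) = 0$ by \eqref{eq:HH} and the hypothesis.
Since $\Phi_{i-1}$ is an iterated extension of copies of $\id$,
the last term of the sequence vanishes.
Hence there is a morphism $d : \Phi_{i-1} \to \id[1]$ such that
$$
 \rho d = \delta_i \rho \circ \theta_{i-1}.
$$
Define the unipotent functor $\Phi_i$ by the exact triangle
$\id \to \Phi_i \to \Phi_{i-1} \xrightarrow{d} \id[1]$.
The last equality allows one to choose a morphism of exact triangles
$$
\begin{array}{ccccccc}
 \rho & \to & \rho \Phi_i & \to & \rho \Phi_{i-1} & \to & \rho[1] \\[2pt]
 \| & & \downarrow {\scriptstyle \theta_i} & &
  \downarrow {\scriptstyle \theta_{i-1}} & & \| \\[2pt]
 \rho & \to & \tau_i \rho & \to & \tau_{i-1} \rho & \to & \rho[1],
\end{array}
$$
and $\theta_i$ is an isomorphism by the five lemma.
Applying \eqref{eq:mate} to each of the three squares,
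one obtains a morphism of exact triangles
$$
\begin{array}{ccccccc}
 \rho^R & \to & \Phi_i \rho^R & \to & \Phi_{i-1} \rho^R & \to & \rho^R[1] \\[2pt]
 \| & & \downarrow {\scriptsty\theta_i^\sharp} & &
  \downarrow {\scriptstyle \theta_{i-1}^\sharp} & & \| \\[2pt]
 \rho^R & \to & \rho^R \tau_i & \to & \rho^R \tau_{i-1} & \to & \rho^R[1].
\end{array}
$$
Thus $\theta_i^\sharp$ is an isomorphism, which completes the induction.
For $i = r$ one obtains
$\tau \rho \rho^R \cong \rho \Phi_r \rho^R \cong \rho \rho^R \tau$.
\end{proof}

\begin{lemma} \label{lm:CY}
Let $\rho : \scP \to \scD$ be an anticanonical functor with $\rho \rho^R = 0$.
If $\scP \ne 0$, then $\HH_{-2}(\scP) \ne 0$.
\end{lemma}

\begin{proof}
The identity morphism of $\rho$ factors through $\rho \rho^R \rho = 0$,
so that $\rho = 0$.
Then \eqref{eq:anticanonical} gives $S_\scP \cong \id[2]$.
By \eqref{eq:HH}, the dual of $\HH_{-2}(\scP)$ is $\Hom(\id, \id)$,
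which is non-zero.
\end{proof}

\begin{proposition} \label{prop:criterion}
Let $\scC$ be a saturated category
with an anticanonical functor to $\scW$ taking values in $\scF$.
Then every non-zero admissible subcategory $\scP \subset \scC$
has $\HH_0(\scP) \ne 0$ or $\HH_{-2}(\scP) \ne 0$.
If $\scC$ has a full exceptional collection, then $K_0(\scP) \ne 0$.
\end{proposition}

\begin{proof}
Let $\rho : \scP \to \scW$ be the restriction of the given functor,
which is again anticanonical, and assume that $\HH_0(\scP) = 0$.
For a vertex $v$ of $Q$, put $Z_v = \rho \rho^R(P_v)$.
This object lies in $\scF$, since it is in the image of $\rho$.
For any unipotent local system $E$,
Lemma \ref{lm:commute} and \eqref{eq:arc} give
$$
 \tau_E(Z_v) \cong \rho \rho^R \tau_E(P_v) \cong Z_v^{\oplus \rank E},
$$
so that $Z_v = 0$ by Proposition \ref{prop:detect}.
Since the $P_v$ generate $\scW$, one has $\rho \rho^R = 0$,
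and Lemma \ref{lm:CY} shows that $\HH_{-2}(\scP) \ne 0$.
The last assertion follows from \eqref{eq:chern}.
\end{proof}

\section{An anticanonical functor from a fibration or a divisor}
\label{sc:geometry}

It remains to verify the hypothesis of Proposition \ref{prop:criterion}.
By a {\em cycle} we mean an irreducible rational curve with one node,
or a polygon of smooth rational curves meeting transversally.

\begin{theorem} \label{th:functor}
Each of the following categories has an anticanonical functor
to a category $\scW$ as in Section \ref{sc:surface},
taking values in $\scF$:
\begin{enumerate}
\item
$D^b \Fuk p$, for a fibration $p$ as in Theorem \ref{th:main}.
\item
$D^b \coh Y$, for a smooth projective surface $Y$
with an anticanonical divisor which is a cycle.
\end{enumerate}
\end{theorem}

Let $M$ be the regular fiber of $p$,
with the line field induced by the relative grading,
and let $(C_1, \dots, C_m)$ be a distinguished basis of vanishing cycles.
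We write $\scB$ for the full subcategory of $\Fuk M$ on these objects,
and $\scA = \Fuk p$ for its directed subcategory.
Thus $\hom_\scA(C_i, C_j)$ is $\hom_\scB(C_i, C_j)$ for $i < j$,
is spanned by the identity for $i = j$, and is zero for $i > j$.
The following lemma is due to Seidel (see \cite{Se2}),
and we include the short argument.

\begin{lemma} \label{lm:fibration}
The functor $D^b \scA \to D^b \scB$ induced by the inclusion is anticanonical.
\end{lemma}

\begin{proof}
In terms of $\scA$-bimodules, the unit of adjunction is the inclusion
$\scA \to \scB$, and the Serre functor is the dual $\scA^\vee$ of the diagonal.
Poincar\'e duality in Floer theory gives a quasi-isomorphism
$\scB \cong \scB^\vee[-1]$ of bimodules \cite[Section (12j)]{Se1}.
The composition
$$
 \scA \to \scB \cong \scB^\vee[-1] \to \scA^\vee[-1]
$$
is an element of $\HH_{-1}(\scA)^\vee$,
which is zero because $\scA$ is directed.
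One thus obtains a morphism $\scB / \scA \to \scA^\vee[-1]$.
Evaluate it on the pair $(C_i, C_j)$.
For $i < j$ both sides vanish.
For $i > j$ it induces the duality isomorphism
$HF^*(C_i, C_j) \cong HF^{1-*}(C_j, C_i)^\vee$.
For $i = j$ it induces the isomorphism $H^1(C_i) \cong H^0(C_i)^\vee$.
Hence it is a quasi-isomorphism.
\end{proof}

\begin{lemma} \label{lm:divisor}
Let $i : D \to Y$ be an anticanonical divisor on a smooth projective surface.
Then $i^* : D^b \coh Y \to \perf D$ is anticanonical.
\end{lemma}

\begin{proof}
The unit $\id \to i_* i^*$ is given by tensoring with $\scO_Y \to \scO_D$.
Its cone is given by tensoring with $\scO_Y(-D)[1] \cong \omega_Y[1]$,
and the Serre functor is given by tensoring with $\omega_Y[2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:functor}]
For (1), choose stops and arcs on $M$ as in Section \ref{sc:surface}.
The derived category of the partially wrapped Fukaya category of $M$ is $\scW$.
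It contains $\Fuk M$ as a full subcategory,
in such a way that graded exact circles are band objects \cite{HKK,LP1,LP2}.
Since $\scF$ is closed under cones,
one obtains a fully faithful functor $D^b \scB \to \scW$ with values in $\scF$.
Compose it with the functor of Lemma \ref{lm:fibration}.

For (2), let $D$ be the cycle and $n$ the number of its components.
Burban and Drozd \cite{BuD} use a tilting complex
to embed $\perf D$ fully faithfully in the derived category
of a gentle algebra whose quiver has no oriented cycle.
Lekili and Polishchuk \cite{LP1} identify this derived category
with $\scW$ for a torus with $n$ boundary components,
and the image of $\perf D$ with a subcategory split-generated by closed curves.
The embedding therefore takes values in $\scF$.
Compose it with the functor of Lemma \ref{lm:divisor}.
\end{proof}

The category $D^b \Fuk p$ has the full exceptional collection
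$(C_1, \dots, C_m)$.
Hence Theorem \ref{th:main} follows from
Theorem \ref{th:functor} and Proposition \ref{prop:criterion}.
Corollary \ref{cor:stacks} follows from it
by the equivalences recalled in the introduction.

Now let $Y$ be as in Theorem \ref{th:surface},
and let $i : D \to Y$ be a reduced anticanonical divisor with at worst nodes.
The curve $D$ is connected since $H^1(Y, \omega_Y) = 0$,
and its dualizing sheaf is trivial.
Hence it is either a cycle or a smooth curve of genus one.
A rational surface has a full exceptional collection,
so the case of a cycle follows from
Theorem \ref{th:functor} and Proposition \ref{prop:criterion}.
The smooth case is covered by the next lemma.
Its proof is an adaptation of the arguments of \cite{Pi,BK},
with Lemma \ref{lm:CY} as the last step.

\begin{lemma} \label{lm:smooth}
Assume that $D$ is smooth,
and let $\scP \subset D^b \coh Y$ be an admissible subcategory
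with $K_0(\scP) = 0$.
Then $\scP = 0$.
\end{lemma}

\begin{proof}
Let $\rho$ be the restriction of $i^*$ to $\scP$,
and define $T$ by the exact triangle
$\rho \rho^R \to \id \to T$.
The functor $i^*$ is spherical, and its cotwist is a shift of the Serre functor.
The restriction of such a functor to an admissible subcategory
is again spherical \cite{Ad},
so $T$ is an autoequivalence of $D^b \coh D$.
It acts trivially on $K_0(D)$, since $K_0(\scP) = 0$.

For a point $q \in D$, the object $T \scO_q$ is indecomposable,
and hence a shift of a sheaf.
Its class in $K_0(D) \cong \bZ \oplus \Pic D$ is that of $\scO_q$,
so it is a shift of $\scO_q$.
It follows that the support of $X_q = \rho^R \scO_q \in \scP$
meets $D$ at most in $q$.

If a curve $C \subset Y$ meets $D$ exactly in $q$,
then $\scO_Y(C)|_D \cong \scO_D(dq)$ for some $d > 0$.
Since $\Pic Y$ is countable, this happens for only countably many $q$.
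Fix any other point $q$, and suppose that $X_q \ne 0$.
Then $\Hom(\rho X_q, \scO_q) = \Hom(X_q, X_q) \ne 0$,
so $q$ belongs to the support of $X_q$.
It is an isolated point of the support by the choice of $q$.
Hence $X_q$ has a non-zero direct summand supported at $q$,
and the thick subcategory generated by this summand
contains the skyscraper sheaf of $q$ on $Y$ \cite{Ne}.
This sheaf has a non-zero class in $K_0(Y)$, a contradiction.
Thus $X_q = 0$, and $\scO_q \to T \scO_q$ is an isomorphism.

An autoequivalence which sends each skyscraper sheaf to a shift of itself
is a shift of the tensor product with a line bundle $L$ \cite{Hu}.
The shift is zero by the last paragraph,
and $L \cong \scO_D$ since $T$ acts trivially on $K_0(D)$.
The morphism $\id \to T$ is then a regular function on $D$
which does not vanish at $q$, and hence is an isomorphism.
This shows that $\rho \rho^R = 0$.
Since $\HH_{-2}(\scP) = 0$ by \eqref{eq:chern},
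Lemma \ref{lm:CY} gives $\scP = 0$.
\end{proof}

This completes the proof of Theorem \ref{th:surface}.

Finally, let $\scT$ be as in Corollary \ref{cor:full}.
Its Grothendieck group is the direct sum of those of the components
of any semiorthogonal decomposition.
These components are admissible because $\scT$ is saturated,
so each non-zero one contributes a free group of positive rank.
Hence there are at most $n$ of them.
In particular, the orthogonal complement
of an exceptional collection of length $n$ is zero,
and Corollary \ref{cor:full} follows.

\begin{thebibliography}{BBKS}

\bibitem[Ad]{Ad}
N.~Addington,
New derived symmetries of some hyperk\"ahler varieties,
{\em Algebr. Geom.} 3 (2016).

\bibitem[AL]{AL}
R.~Anno and T.~Logvinenko,
Spherical DG-functors,
{\em J. Eur. Math. Soc.} 19 (2017).

\bibitem[BM]{BM}
V.~Bekkert and H.~Merklen,
Indecomposables in derived categories of gentle algebras,
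{\em Algebr. Represent. Theory} 6 (2003).

\bibitem[BBKS]{BBKS}
C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Katzarkov and P.~Sosna,
Determinantal Barlow surfaces and phantom categories,
{\em J. Eur. Math. Soc.} 17 (2015).

\bibitem[BK]{BK}
L.~Borisov and K.~Kemboi,
Non-existence of phantoms on some non-generic blowups of projective spaces,
{\em Proc. Amer. Math. Soc.} 153 (2025).

\bibitem[BrD]{BrD}
C.~Brav and T.~Dyckerhoff,
Relative Calabi--Yau structures,
{\em Compos. Math.} 155 (2019).

\bibitem[BuD]{BuD}
I.~Burban and Y.~Drozd,
Tilting on non-commutative rational projective curves,
{\em Math. Ann.} 351 (2011).

\bibitem[Ef]{Ef}
A.~Efimov,
Wall finiteness obstruction for DG categories,
preprint.

\bibitem[FU1]{FU1}
M.~Futaki and K.~Ueda,
Exact Lefschetz fibrations associated with dimer models,
{\em Math. Res. Lett.} 17 (2010).

\bibitem[FU2]{FU2}
M.~Futaki and K.~Ueda,
Homological mirror symmetry for Brieskorn--Pham singularities,
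{\em Selecta Math.} 17 (2011).

\bibitem[GO]{GO}
S.~Gorchinskiy and D.~Orlov,
Geometric phantom categories,
{\em Publ. Math. IH\'ES} 117 (2013).

\bibitem[HKK]{HKK}
F.~Haiden, L.~Katzarkov and M.~Kontsevich,
Flat surfaces and stability structures,
{\em Publ. Math. IH\'ES} 126 (2017).

\bibitem[Hu]{Hu}
D.~Huybrechts,
{\em Fourier--Mukai transforms in algebraic geometry},
Oxford University Press, 2006.

\bibitem[IOU]{IOU}
A.~Ishii, S.~Okawa and H.~Uehara,
Exceptional collections on $\Sigma_2$,
preprint.

\bibitem[KaO]{KaO}
K.~Kawatani and S.~Okawa,
Nonexistence of semiorthogonal decompositions and sections of the canonical bundle,
arXiv:1508.00564.

\bibitem[Kr]{Kr}
J.~Krah,
A phantom on a rational surface,
{\em Invent. Math.} 235 (2024).

\bibitem[KuO]{KuO}
S.~Kuleshov and D.~Orlov,
Exceptional sheaves on del Pezzo surfaces,
{\em Izv. Ross. Akad. Nauk Ser. Mat.} 58 (1994).

\bibitem[Ku1]{Ku1}
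A.~Kuznetsov,
Hochschild homology and semiorthogonal decompositions,
arXiv:0904.4330.

\bibitem[Ku2]{Ku2}
A.~Kuznetsov,
Semiorthogonal decompositions in algebraic geometry,
{\em Proceedings of the ICM}, Seoul, 2014.

\bibitem[LP1]{LP1}
Y.~Lekili and A.~Polishchuk,
Auslander orders over nodal stacky curves and partially wrapped Fukaya categories,
{\em J. Topol.} 11 (2018).

\bibitem[LP2]{LP2}
Y.~Lekili and A.~Polishchuk,
Derived equivalences of gentle algebras via Fukaya categories,
{\em Math. Ann.} 376 (2020).

\bibitem[Ne]{Ne}
A.~Neeman,
The chromatic tower for $D(R)$,
{\em Topology} 31 (1992).

\bibitem[OPS]{OPS}
S.~Opper, P.-G.~Plamondon and S.~Schroll,
A geometric model for the derived category of gentle algebras,
arXiv:1801.09659.

\bibitem[Pi]{Pi}
D.~Pirozhkov,
Admissible subcategories of del Pezzo surfaces,
{\em Adv. Math.} 424 (2023).

\bibitem[Se1]{Se1}
P.~Seidel,
{\em Fukaya categories and Picard--Lefschetz theory},
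European Mathematical Society, 2008.

\bibitem[Se2]{Se2}
P.~Seidel,
Symplectic homology as Hochschild homology,
in {\em Algebraic geometry, Seattle 2005},
Proc. Sympos. Pure Math. 80, 2009.

\bibitem[St]{St}
J.~Stallings,
Homology and central series of groups,
{\em J. Algebra} 2 (1965).

\bibitem[TV]{TV}
B.~To\"en and M.~Vaqui\'e,
Moduli of objects in dg-categories,
{\em Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).

\end{thebibliography}

\end{document}
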